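# Generalized Springer theory and the Fourier transform for p-adic classical groups

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Lusztig [L10] attaches a weight function to each block of the generalized Springer correspondence and extends it to an affine Weyl group in two ways. The first extension acts on the homology of generalized affine Springer fibres. The second describes a Hecke algebra of a $p$-adic group.

The two subjects are linked by a conjecture of [L8], [L9]. The class functions on a split $p$-adic group that come from such fibres (the unipotent almost characters) should be obtained from the characters of unipotent representations by interchanging two commuting semisimple elements of the dual group. Aubert, Ciubotaru and Romano [ACR] gave this conjecture a form involving only parahoric restriction: the interchange should restrict to the nonabelian Fourier transform of the finite reductive quotients. In this paper we prove that form of the conjecture for symplectic and even orthogonal groups of arbitrary rank.

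**0.2.** Let $F$ be a nonarchimedean local field whose residue field has odd order $q$. Let $n\ge2$. We consider two cases.

(C) $G=Sp_{2n}(F)$ and $N=2n+1$.

(D) $G$ is either of the two groups $O(V)$, where $V$ is a quadratic space of dimension $2n$ with trivial discriminant, and $N=2n$. Representations of the two groups are added formally.

A *triple* $(u,s,h)$ consists of three commuting elements of $SO_N(\mathbf C)$, with $u$ unipotent and $s,h$ semisimple with eigenvalues of absolute value $1$. Let $\tilde A(u,s)$ be the component group of the centralizer of $(u,s)$ in $O_N(\mathbf C)$. Let $A(u,s)$ be its subgroup of determinant $1$ in case (C), and the whole group in case (D). The tempered irreducible unipotent representations are the $\pi(u,s,\phi)$, $\phi\in\operatorname{Irr}A(u,s)$; the parametrization is recalled and normalized in §3. Set
$$\Pi(u,s,h)=\sum_{\phi\in\operatorname{Irr}A(u,s)}\phi(h)\,\pi(u,s,\phi).$$

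Let $\operatorname{res}\pi$ be the sum of the parahoric restrictions of $\pi$ to the groups $Sp_{2a}(q)\times Sp_{2b}(q)$, or $O^\pm_{2a}(q)\times O^\pm_{2b}(q)$, with $a+b=n$ (see 3.1). Let $\mathrm{FT}$ be the nonabelian Fourier transform on unipotent characters of these groups (see 1.2). Our main result is the following.

**Theorem.** *For every triple $(u,s,h)$ we have*
$$\mathrm{FT}\,\operatorname{res}\Pi(u,s,h)=\operatorname{res}\Pi(u,h,s).$$

The triple need not be elliptic, and the roots of unity allowed in [ACR] do not appear. In 5.2 we deduce an explicit expansion of each almost character of $Sp_{2n}(F)$ in terms of irreducible characters.

**0.3.** For $SO_{2n+1}$ the corresponding result is due to Mœglin and Waldspurger [MW] and Waldspurger [W2]. Elliptic versions for exceptional groups are in [CO], [C]. The groups $SL_n$, $PGL_n$ and $Sp_4$ are treated in [ACR]. To my knowledge the symplectic and even orthogonal cases were open in general rank. We do not treat spin groups or the other isogeny types. Our almost characters are defined by counting points, and we do not compare them with the homological definition in [L9].

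The proof writes $\operatorname{res}\Pi(u,s,h)$ as a product of operators applied to $1$, with one operator for each Jordan block of $u$. The operators are of four kinds, according to the eigenvalues $(\pm1,\pm1)$ of $(s,h)$ on the block. We show that the Fourier transform permutes the four kinds, up to explicit signs. The model is the boson-fermion correspondence [F] for $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, although no vertex algebra theory is used.

The operators of §2 are of the type introduced by Jing [J]; see also [OS]. Formula 2.3(a) is an operator version of raising operator formulas of Shoji [Sh2], Waldspurger [W3] and La [La]. We prove it here because the exact signs matter. The commutation of the Fourier transform with hook removal (1.5) goes back to Asai [As].

**0.4. Notation.** We write $\mathsf s_\alpha,\mathsf h_k,\mathsf e_k,\mathsf p_k$ for the Schur, complete, elementary and power sum symmetric functions [M]. We use plethystic brackets and set $\Omega[zX]=\sum_k z^k\mathsf h_k[X]$. The signs $\pm$ are identified with $\pm1$. We shall use Bernstein's formula
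$$\Omega[zX]\,\mathsf s_\alpha[X-z^{-1}]=\sum_{r\in\mathbf Z}z^r\,\mathsf s_{(r,\alpha)}[X].$$
Here $\mathsf s_{(r,\alpha)}=(-1)^l\mathsf s_{\alpha'}$ if $\alpha'=(\alpha_1-1,\dots,\alpha_l-1,r+l,\alpha_{l+1},\dots)$ is a partition for some $l\ge0$, and $\mathsf s_{(r,\alpha)}=0$ otherwise.

Let $W_k$ be the Weyl group of type $B_k$. Its irreducible characters are identified with the products $\mathsf s_{\alpha^+}[X_+]\mathsf s_{\alpha^-}[X_-]$, $|\alpha^+|+|\alpha^-|=k$. The trivial character is $\mathsf h_k[X_+]$, and $\mathsf h_k[X_-]$ is the other character that is trivial on $S_k$.

Let $v_+,v_-$ be the standard basis of $\mathbf C^2$. Set
$$\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \tau=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \omega=\sigma\tau,\quad \Phi=\frac{\sigma+\tau}{\sqrt2}.$$
Then $\Phi^2=1$, $\Phi\sigma\Phi=\tau$, $\Phi\omega\Phi=-\omega$, $\omega^2=-1$ and $\omega v_a=av_{-a}$.

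## 1. Symbols and the Fourier transform

**1.1. Symbols.** Let $\mathcal R$ be the ring of symmetric functions in two alphabets $X_+,X_-$, with coefficients in $\mathbf C[\xi,\xi^{-1}]$. A *symbol* of defect $d\in\mathbf Z$ is an element
$$[d;\alpha^+,\alpha^-]=\mathsf s_{\alpha^+}[X_+]\,\mathsf s_{\alpha^-}[X_-]\,\xi^d .$$
We give $\mathcal R$ the bilinear form $\langle\,,\rangle$ for which the symbols are orthonormal. A symbol is determined by its rows
$$S_a=\{\alpha^a_i+ad/2-i;\ i\ge1\},\qquad a=\pm .$$

A *family* consists of the symbols with given $S_+\cup S_-$ and $S_+\cap S_-$. Let $z_1>\dots>z_r$ be the *singles* of the family, that is, the numbers lying in exactly one row. They can be distributed between the rows arbitrarily. If $z_i\in S_{a_i}$, then $d=\sum a_i$; in particular $d\equiv r\pmod 2$.

Put $\eta_i=(-1)^{i-1}a_i$ and identify the symbol with $v_{\eta_1}\otimes\dots\otimes v_{\eta_r}$. The span of the family becomes $(\mathbf C^2)^{\otimes r}$. Define involutions $\hat\sigma,\hat\tau,\mathcal F$ of $\mathcal R$ by letting them act on this span as $\sigma^{\otimes r},\tau^{\otimes r},\Phi^{\otimes r}$. We have
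$$\hat\sigma[d;\alpha^+,\alpha^-]=[-d;\alpha^-,\alpha^+],\qquad \hat\tau=(-1)^{\lfloor d/2\rfloor}\ \text{ in defect } d .$$

**1.2. Unipotent characters.** The rank of $[d;\alpha^+,\alpha^-]$ is $|\alpha^+|+|\alpha^-|+\lfloor d^2/4\rfloor$.

The unipotent characters of $Sp_{2m}(q)$ correspond to the symbols of rank $m$ and odd defect, taken modulo $\hat\sigma$ (see [L1]). Let $pr$ send a symbol to the corresponding character. In a family, represent each character by its symbol with $d\equiv1\pmod4$, and set $M=\{i;\eta_i=-\}$. This is a set of even cardinality. By [L1, Ch. 4], the matrix of $\mathrm{FT}$ is $2^{-(r-1)/2}(-1)^{|M\cap M'|}$.

The matrix of $\mathcal F$ is $2^{-r/2}(-1)^{|M\cap M'|}$, where now $M,M'$ are arbitrary subsets of $\{1,\dots,r\}$. Grouping each $M'$ with its complement, we obtain

(a) *On symbols of odd defect, $pr\circ\mathcal F=\sqrt2\;\mathrm{FT}\circ pr\circ(1+\hat\tau)/2$.*

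The unipotent characters of $O^+_{2m}(q)$ and $O^-_{2m}(q)$ correspond to the symbols of rank $m$ with $d\equiv0$ and $d\equiv2\pmod4$, respectively. Here $\hat\sigma$ is multiplication by $\det$ (see [AMR]). On the sum of these two spaces we take $\mathrm{FT}=\mathcal F$. On vectors fixed by $\hat\sigma$ and $\hat\tau$ this induces Lusztig's transform for $SO^+_{2m}(q)$.

For a product of two groups, $\mathrm{FT}$ is the tensor product of the two transforms.

**1.3. Duality.** Define $D[d;\alpha^+,\alpha^-]=[d;(\alpha^-)^t,(\alpha^+)^t]$, where $t$ denotes transposition. Then $D$ commutes with $\hat\sigma$ and $\hat\tau$.

(a) *We have $\mathcal FD=D\mathcal F$ in odd defect, and $\mathcal FD=D\hat\sigma\hat\tau\mathcal F$ in even defect.*

Indeed, row $a$ of the new symbol consists of the $-1-y$ with $y\in(d/2+\mathbf Z)-S_{-a}$. Thus $D$ maps families to families, reverses the order of the singles, and keeps each single in its row. So $D$ is the reversal of the tensor factors when $r$ is odd, and is that reversal composed with $\hat\sigma$ when $r$ is even. Since $\mathcal F\hat\sigma=\hat\tau\mathcal F$, (a) follows.

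**1.4. Adding an entry.** For $a=\pm$ define $\chi_a(z)=\sum_{j\in\frac12\mathbf Z}\chi_{a,j}z^j$ by
$$\chi_a(z)(f\xi^d)=z^{ad/2}\,\Omega[zX_a]\,f[X_a-z^{-1}]\,\xi^{d+a},$$
the alphabet $X_{-a}$ being unchanged. By Bernstein's formula, $\chi_{a,j}$ kills a symbol unless $j\in(d/2+\mathbf Z)-S_a$. In the remaining case it adjoins $j$ to $S_a$, subtracts $1/2$ from all entries, and multiplies by $(-1)^{\#\{x\in S_a;\,x>j\}}$.

The following is the basic property of $\mathcal F$.

(a) *On symbols of defect $d$ we have*
$$\mathcal F\,\chi_{a,j}\hat\tau\,\mathcal F=(-1)^d\sum_b\Phi_{ab}\,\chi_{b,j}\hat\tau .$$

Fix $j$ and a family with $r$ singles. We may assume that $j\in d/2+\mathbf Z$ and $j\notin S_+\cap S_-$. Then both operators $\chi_{\pm,j}$ map the span of this family to the span of one other family. Let $p$ be the number of singles greater than $j$. In this proof, a sign $\pm$ in front of a formula depends only on $j$ and the family.

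The sign occurring in $\chi_{a,j}$ is
$$\pm\prod_{i\le p}(-aa_i)=\pm\,a^p\eta_1\cdots\eta_p .$$
The position of each single smaller than $j$ changes by one, so its $\eta_i$ changes sign.

Suppose first that $j$ lies in neither row. It becomes a single in position $p+1$, with $\eta=(-1)^pa$. Since $a^pv_{(-1)^pa}=\pm\omega^pv_a$, we get
$$\chi_{a,j}\hat\tau=\pm\,1^{\otimes p}\otimes(\omega^pv_a)\otimes\omega^{\otimes(r-p)},$$
where the middle vector is inserted as a new tensor factor.

Suppose next that $j=z_{p+1}$. The result is zero unless $\eta_{p+1}=(-1)^{p+1}a$, and this single then disappears. Taking $\hat\tau$ into account, we get
$$\chi_{a,j}\hat\tau=\pm\,1^{\otimes p}\otimes(\omega^{p+1}v_a)^*\otimes\omega^{\otimes(r-p-1)},$$
where $(\ )^*$ denotes scalar product with the given vector.

In both formulas $\omega$ occurs $r$ times. Conjugation by $\mathcal F$ replaces $\omega$ by $-\omega$ and $v_a$ by $\Phi v_a$. Since $r\equiv d\pmod2$, this proves (a).

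**1.5.** Let $\partial_k$ be the adjoint of multiplication by $\mathsf p_k[X_++X_-]$. The Murnaghan–Nakayama rule gives
$$\partial_k=\sum_{a,j}\chi_{a,j-k}\,\chi_{a,j}^*=\sum_{a,j}(\chi_{a,j-k}\hat\tau)(\chi_{a,j}\hat\tau)^*.$$
Since $\mathcal F$ and $\Phi$ are orthogonal, 1.4(a) shows that $\mathcal F$ commutes with $\partial_k$. It therefore also commutes with the adjoint of $\partial_k$. Hence:

(a) *$\mathcal F$ commutes with multiplication by any $f[X_++X_-]$. It also commutes with any substitution $\mathsf p_k[X_a]\mapsto\mathsf p_k[X_a]+c_k$ $(k\ge1,\ a=\pm)$ in which the constants $c_k$ do not depend on $a$.*

## 2. A product formula for generalized Springer representations

**2.1.** In this section the defect is denoted by $m$, and $N\ge0$ is arbitrary. Let $u\in O_N(\mathbf C)$ be unipotent, with Jordan type $k_1\ge k_2\ge\cdots$, completed by zeros. An irreducible character $\phi$ of the component group of its centralizer is a function with values $\pm1$ on the set of odd numbers occurring among the $k_i$.

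Group the even $k_i$, including the zeros, into consecutive equal pairs. Define a sequence $c(u)=(c_1,c_2,\dots)$ by
$$c_i=\frac{k_i-1}{2}-i\ \text{ if $k_i$ is odd},\qquad c_i=c_{i+1}=\frac{k_i}2-i-1\ \text{ for a pair in places } i,i+1 .$$

To a symbol $\Lambda=[m;\alpha^+,\alpha^-]$ attach the sets
$$A_a=\{\alpha_i^a+am-2i;\ i\ge1\},\qquad a=\pm.$$
Two elements of $A_a$ differ by at least $2$. Let $c(\Lambda)$ be the sequence of all elements of $A_+$ and $A_-$, with multiplicity, in decreasing order.

The generalized Springer correspondence for $O_N$ ([L2, §13]; see [AMS] for disconnected groups) is a bijection
$$(u,\phi)\leftrightarrow\Lambda,\qquad N=m^2+2k,\quad k=|\alpha^+|+|\alpha^-|.$$
It is given by $c(\Lambda)=c(u)$ and the following rule. An even pair contributes one entry to each of $A_+,A_-$. For odd $k_i$,
$$c_i\in A_{\epsilon_i},\qquad \epsilon_i=(-1)^{i-1}\phi(k_i).$$
Replacing $\phi$ by $\phi\cdot\det$ replaces $\Lambda$ by $\hat\sigma\Lambda$. On passing to $SO_N$ one forgets the order of the two sets. The block of $\Lambda$ has Weyl group $W_k$ and weight function $|m|,1,\dots,1$, as in [L10, 1.5]. For $m=0$ this means $W(D_k)$ extended by its diagram automorphism.

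We order the sequences $c$ lexicographically. At the first place where two Jordan types differ, an even part is necessarily the beginning of a pair. It follows from the formulas above that $u\mapsto c(u)$ preserves the lexicographic order. In particular, if the class of $u'$ is strictly larger than that of $u$ in the closure order, then $c(u')>c(u)$.

**2.2.** Let $H_t(\Lambda)\in\mathcal R[t]$ be $\xi^m$ times the graded character of $W_k$ on the $\phi$-part of the cohomology of the generalized Springer fibre. We count degrees downwards from the Springer representation, so that $H_0(\Lambda)=\Lambda$. Put $H(u,\phi)=H_1(\Lambda)$. For fixed $m,k$ set
$$\langle f,g\rangle_t=|W_k|^{-1}\sum_{w\in W_k}f(w)g(w)\det(1-tw).$$

We use the triangularity and orthogonality of generalized Green functions ([L3, §24], [K]):

(a) *$H_t(\Lambda)-\Lambda$ is a combination of symbols attached to strictly larger unipotent classes.*

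(b) *$\langle H_t(\Lambda),H_t(\Lambda')\rangle_t=0$ if $\Lambda,\Lambda'$ are attached to different classes.*

For $m=0$, the vanishing of Ext groups in [K] for $W(D_k)$ implies the same vanishing for $W_k$. Thus (b) holds in this case too.

Let $\mathcal R_{>c}$ be the span over $\mathbf C(t)$ of the symbols with the given $m,k$ and with sequence greater than $c$. By (a), for $c=c(\Lambda)$ this space is also spanned by the corresponding $H_t(\Lambda')$. The form $\langle\,,\rangle_t$ is nondegenerate on it, as one sees at $t=0$. Hence:

(c) *$H_t(\Lambda)$ is the unique element of $\Lambda+\mathcal R_{>c(\Lambda)}$ which is orthogonal to $\mathcal R_{>c(\Lambda)}$ for $\langle\,,\rangle_t$.*

**2.3.** Define $\psi^t_a(z)=\sum_{j\in\mathbf Z}\psi^t_{a,j}z^j$ by
$$\psi^t_a(z)(f\xi^m)=z^{am}\,\Omega[zX_a]\,f[X_a-z^{-1},\,X_{-a}+tz^{-1}]\,\xi^{m+a}.$$

Assume that the nonzero parts of $u$ are all odd, say $k_i=2j_i+1$ for $1\le i\le M$. The signs $\epsilon_1,\dots,\epsilon_M$ attached to the various $\phi$ are exactly those satisfying $\epsilon_{i+1}=-\epsilon_i$ whenever $k_{i+1}=k_i$. We call such sequences *admissible*.

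(a) *For such $(u,\phi)$, with symbol $\Lambda$, we have $H_t(\Lambda)=\psi^t_{\epsilon_1,j_1}\cdots\psi^t_{\epsilon_M,j_M}1$.*

Denote the right side by $Q$. In 2.4 and 2.5 we verify the two conditions of 2.2(c), by induction on $M$. The case $M=0$ is trivial.

Put $a=\epsilon_1$ and $j=j_1$. Let $\Lambda_0$ and $Q_0$ be attached to the admissible sequence obtained by removing the first term. For a sequence $c$ write $j*c=(j-1,c_1-1,c_2-1,\dots)$. With $c^0=c(\Lambda_0)$ we have
$$c(\Lambda)=j*c^0,\qquad c^0_p\le j-p\ \text{ for all } p\ge1 .$$

We shall use the following description of the passage from $\mathsf s_{\alpha^a}[X_a]\xi^m$ to a nonzero $\mathsf s_{(r,\alpha^a)}[X_a]\xi^{m+a}$, with $l$ as in 0.4.

(b) *The $l$ largest elements of $A_a$ are unchanged. They are followed by a new element $r+am-1-l$. The other elements of $A_a$ decrease by $1$. If $\alpha^{-a}$ is unchanged, all elements of $A_{-a}$ decrease by $1$.*

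**2.4.** We show that $Q\in\Lambda+\mathcal R_{>c(\Lambda)}$. For $\Lambda'=[m;\alpha^+,\alpha^-]$ we have
$$\psi^t_{a,j}\Lambda'=\sum_{i\ge0}t^i\,\mathsf s_{(j-am+i,\alpha^a)}[X_a]\,(\mathsf h_i^\perp\mathsf s_{\alpha^{-a}})[X_{-a}]\,\xi^{m+a},$$
where $\mathsf h_i^\perp$ is the adjoint of multiplication by $\mathsf h_i$.

By 2.3(b), in a nonzero term the largest element of the new set $A_a$ is at least $(j+i-1-l)+2l$. If $(i,l)\ne(0,0)$, this is greater than $j-1$, so the term lies in $\mathcal R_{>c(\Lambda)}$.

If $i=l=0$, the new sequence is the decreasing rearrangement of $j*c(\Lambda')$. It is greater than $j*c^0$ when $c(\Lambda')>c^0$. When $\Lambda'=\Lambda_0$, the term with $i=0$ is $\Lambda$ itself. The assertion now follows from the induction hypothesis on $Q_0$.

**2.5.** We show that $Q$ is orthogonal to $\mathcal R_{>c(\Lambda)}$. Put $\tilde f=f[X_+-tX_-,\,X_--tX_+]$. This substitution multiplies $\mathsf p_r[X_+]\pm\mathsf p_r[X_-]$ by $1\mp t^r$. Hence $\langle f,g\rangle_t=\langle\tilde f,g\rangle$. It is therefore enough to prove:

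(a) *For each symbol occurring in $\tilde Q$ and each $p$, the sum of the first $p$ terms of its sequence is at most the corresponding sum for $c(\Lambda)$.*

Substitution in the definition of $\psi^t_a(z)$ gives $\tilde Q=\tilde\psi\,\tilde Q_0$, where
$$\tilde\psi\,\Lambda'=\sum_{i\ge0}(-t)^i\,\mathsf s_{(j-am-i,\alpha^a)}[X_a]\,(\mathsf e_i\mathsf s_{\alpha^{-a}})[X_{-a}]\,\xi^{m+a}.$$
Let $\Lambda'$ occur in $\tilde Q_0$. By 2.3(b) and Pieri's rule, the entries of any symbol occurring in $\tilde\psi\Lambda'$ are the numbers $c_\nu(\Lambda')-1+\delta_\nu$, with $\delta_\nu\in\{0,1\}$, together with one new entry $j-1-\sum_\nu\delta_\nu$.

Choose $p$ of these entries. If the new entry is among them, then by the induction hypothesis their sum is at most
$$j-1+\sum_{\nu<p}(c^0_\nu-1).$$
This is the sum of the first $p$ terms of $c(\Lambda)$. If the new entry is not among them, their sum is at most $c_1^0+\dots+c^0_p$. This satisfies the same bound, since $c^0_p\le j-p$. We have proved (a), and with it 2.3(a).

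**2.6.** From now on $t=1$, and we omit the superscript $t$.

(a) *We have $\psi_{a,j}^2=0$ and $\psi_{+,j}\psi_{-,j}+\psi_{-,j}\psi_{+,j}=\mathsf h_{2j+1}[X_++X_-]$. The last operator commutes with every $\psi_{a,i}$.*

The product $\psi_a(z)\psi_a(w)$ is $z-w$ times an expression symmetric in $z,w$. This gives the first equality.

In defect $m$, the products $\psi_+(z)\psi_-(w)$ and $\psi_-(w)\psi_+(z)$ are
$$\frac{z^{m-1}w^{-m}}{1-w/z}\,B\qquad\text{and}\qquad\frac{z^{m}w^{-m-1}}{1-z/w}\,B,$$
expanded in powers of $w/z$ and $z/w$, respectively. Here $B$ is the substitution $X_\pm\mapsto X_\pm\mp(z^{-1}-w^{-1})$, followed by multiplication by $\Omega[zX_++wX_-]$. Their sum is $(\sum_{i\in\mathbf Z}z^iw^{-i-1})B$, so we may put $w=z$ in $B$. The coefficient of $z^jw^j$ gives the second equality.

The last assertion holds because the substitution in $\psi_a(z)$ fixes $X_++X_-$.

## 3. Parahoric restrictions

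**3.1.** Let $\varpi$ be a uniformizer of $F$. For $a+b=n$, let $K_{a,b}\subset G$ be the stabilizer of a lattice $\mathcal L$ with $\varpi\mathcal L^\sharp\subset\mathcal L\subset\mathcal L^\sharp$ and $\dim\mathcal L^\sharp/\mathcal L=2b$, when such a lattice exists. Here $\mathcal L^\sharp$ is the dual lattice.

The reductive quotient of $K_{a,b}$ is $Sp_{2a}(q)\times Sp_{2b}(q)$ in case (C). In case (D) it is $O^\epsilon_{2a}(q)\times O^\epsilon_{2b}(q)$, where $\epsilon=+$ exactly when $V$ is split. We define $\operatorname{res}\pi$ as the sum, over $a,b$, of the invariants of $\pi$ under the prounipotent radical of $K_{a,b}$.

By 1.2, $\operatorname{res}\pi$ is an element of $\mathcal R\otimes\mathcal R$, or of its image under $pr\otimes pr$. We use $X'_\pm,d'$ for the first factor and $X''_\pm,d''$ for the second.

**3.2. Hecke algebras.** We recall the classification of unipotent representations from [Mo], [L5], [So2].

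The blocks are indexed by pairs of cuspidal unipotent characters. Equivalently, they are indexed by pairs of integers $(d',d'')$ with
$$d'\equiv d''\!\!\pmod4,\qquad d'\equiv N\!\!\pmod 2,\qquad k:=n-\lfloor d'^2/4\rfloor-\lfloor d''^2/4\rfloor\ge0 .$$
In case (C), the pairs $(d',d'')$ and $(-d',-d'')$ index the same block.

The block is the module category of the affine Hecke algebra of type $\tilde C_k$, with generators $T_0,\dots,T_k$ and quadratic relations
$$(T_i-q^{L_i/2})(T_i+q^{-L_i/2})=0,\qquad (L_0,\dots,L_k)=(d',1,\dots,1,d'').$$
(Changing the sign of $d'$ or $d''$ in these relations amounts to changing the sign of $T_0$ or $T_k$.)

If $\pi$ corresponds to a module $E$, then $\operatorname{res}\pi$ is obtained as follows. Restrict $E$ to the finite subalgebras of type $B_{k'}\times B_{k''}$, $k'+k''=k$. Pass to characters of $W_{k'}\times W_{k''}$ by deformation, add the results, and multiply by $\xi^{d'}\otimes\xi^{d''}$. In case (C), apply $pr\otimes pr$. Twisting $E$ by the involution $T_i\mapsto-T_i^{-1}$ changes the result by $D\otimes D$.

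**3.3. The parametrization.** Lusztig's reduction [L4] replaces this algebra, near a given unitary central character, by a product of graded Hecke algebras. The eigenvalues $1$ and $-1$ give factors of type $B$, with parameters $m^+,1,\dots,1$ and $m^-,1,\dots,1$, where
$$d'=m^++m^-,\qquad d''=m^+-m^- .\tag a$$
The other eigenvalues give factors of type $A$. The factors of type $B$ are the algebras attached to the blocks of defects $m^+$ and $m^-$ in 2.1. This is the matching of weight functions on which the classification rests.

Let $(u,s)$ be as in 0.2 and let $\phi\in\operatorname{Irr}\tilde A(u,s)$. On the two eigenspaces $\ker(s\mp1)$ we obtain pairs as in 2.1, with symbols of defects $m^\pm$. On the other eigenspaces we obtain unipotent elements of general linear groups. By [L5], [L6], [AMS], these data determine a tempered irreducible module of the graded algebra. This gives a tempered irreducible representation in the block (a), which is $\pi(u,s,\phi)$. In case (C) it is unchanged when $\phi$ is multiplied by $\det$, so it depends only on the restriction of $\phi$ to $A(u,s)$.

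The classification involves choices on cuspidal representations, and a choice of sign when $m^\pm=0$. We fix them by (a) and by the rule for $\epsilon_i$ in 2.1.

At $q=1$ the affine Hecke algebra becomes the group algebra of $D_\infty\wr S_k$, where $D_\infty$ is generated by two involutions $t',t''$. We use the following standard consequence of the construction; see [L6], [R], [So1].

(b) *Twist the module of $\pi(u,s,\phi)$ by $T_i\mapsto-T_i^{-1}$. The result lies in a continuous family of modules, with $q$ decreasing to $1$. At $q=1$ it is induced from $W_s\ltimes\langle t't''\rangle^k$. The lattice acts by the character given by $s$, and its stabilizer $W_s\subset W_k$ acts by the total generalized Springer representation of $(u,\phi)$.*

The restrictions to finite subalgebras are constant along such a family.

**3.4.** Let $u^\pm$ be the unipotent element formed by the Jordan blocks of odd size of $u$ on $\ker(s\mp1)$. Thus $\phi=(\phi^+,\phi^-)$, with $\phi^\pm$ attached to $u^\pm$. All the remaining Jordan blocks of $u$ come in pairs of equal size. Let $\mu$ be the partition having one part for each such pair. Put
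$$Y=X'_++X'_-+X''_++X''_- .$$
Define a ring homomorphism $\rho:\mathcal R\otimes\mathcal R\to\mathcal R\otimes\mathcal R$ by
$$X_a\otimes1\mapsto X'_a+X''_a,\qquad 1\otimes X_a\mapsto X'_a+X''_{-a},$$
$$\xi^{m^+}\otimes\xi^{m^-}\mapsto\xi^{m^++m^-}\otimes\xi^{m^+-m^-}.$$
Set
$$P(u,s,\phi)=\mathsf h_\mu[Y]\;\rho\bigl(H(u^+,\phi^+)\otimes H(u^-,\phi^-)\bigr).$$

(a) *We have $\operatorname{res}\pi(u,s,\phi)=(D\otimes D)P(u,s,\phi)$, with $pr\otimes pr$ applied in case (C).*

We compute the restrictions of the module in 3.3(b). For a representation $U$ of $D_\infty$ and a partition $\alpha$, consider the representation $U^{\otimes|\alpha|}\otimes\alpha$ of $D_\infty\wr S_{|\alpha|}$. The sum of its restrictions to the groups $W_{k'}\times W_{k''}$ is $\mathsf s_\alpha[U'+U'']$. Here $U'$ is the sum of the $X'_a$ over the eigenvalues $a$ of $t'$ on $U$, and $U''$ is defined similarly using $t''$. By Mackey's formula, induction products correspond to products of symmetric functions.

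For an eigenvalue $\lambda=\pm1$ of $s$, the representations $U$ that occur are the characters $t'\mapsto a$, $t''\mapsto\lambda a$. This gives the homomorphism $\rho$. By the induction theorem for generalized Springer representations ([L7], [AMS]), a pair of blocks of even size $l$ in such an eigenspace contributes a factor $\mathsf h_l[X_++X_-]$. Its image under $\rho$ is $\mathsf h_l[Y]$.

For a pair of eigenvalues $\lambda\ne\lambda^{-1}$, the representation $U$ has dimension $2$ and $U'+U''=Y$. The total Springer representation of a general linear group is the product of the $\mathsf h_l$ over the Jordan blocks. So a pair of blocks of size $l$ again contributes $\mathsf h_l[Y]$. Now (a) follows from 3.2.

## 4. The interchange

**4.1.** Write $\mathcal F_2,\sigma_2,\tau_2,D_2$ for the tensor squares of $\mathcal F,\hat\sigma,\hat\tau,D$. We work in the part of $\mathcal R\otimes\mathcal R$ where $d'\equiv d''\pmod2$. It is stable under these operators, and $\tau_2$ acts on it by $(-1)^{(d'-d'')/2}$.

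Let $\Theta(z)$ be the substitution which adds $\frac12z^{-k}$ to $\mathsf p_k$ of each of the four alphabets $X'_\pm,X''_\pm$, for all $k\ge1$. Set
$$\Psi_{ab}(z)=\sum_{j\in\mathbf Z}\Psi_{ab,j}z^j=\bigl(\chi_a(z)\otimes\chi_b(z)\bigr)\Theta(z).$$

(a) *We have $\rho\circ(\psi_a(z)\otimes1)=\Psi_{a,a}(z)\circ\rho$ and $\rho\circ(1\otimes\psi_a(z))=\Psi_{a,-a}(z)\circ\rho$.*

The substitution in $\Psi_{ab}(z)$ subtracts $\frac12z^{-k}$ from $\mathsf p_k[X'_a]$ and $\mathsf p_k[X''_b]$. It adds $\frac12z^{-k}$ to $\mathsf p_k[X'_{-a}]$ and $\mathsf p_k[X''_{-b}]$. Thus it subtracts $z^{-1}$ from $X'_a+X''_b$, adds $z^{-1}$ to $X'_{-a}+X''_{-b}$, and fixes the other two sums.

After this substitution, $\Psi_{ab}(z)$ multiplies by $\Omega[z(X'_a+X''_b)]$ and by $z^{(ad'+bd'')/2}$. By 3.3(a), the exponent is $am^+$ if $b=a$, and is $am^-$ if $b=-a$. Finally, $(d',d'')$ increases by $(a,b)$. This increases the relevant one of $m^\pm$ by $a$ and fixes the other. Comparing with 2.3, we obtain (a).

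**4.2.** For $x,y\in\{0,1\}$ define
$$\gamma^{xy}_j=\sum_{a}a^y\,\Psi_{a,(-1)^xa,\,j}=\sum_{a,b}(\tau^y\sigma^x)_{ab}\,\Psi_{ab,j}.$$

(a) *We have $\mathcal F_2\,\gamma_j^{xy}\tau_2\,\mathcal F_2=(-1)^{xy}\,\gamma_j^{yx}\tau_2$.*

By 1.5(a), $\Theta(z)$ commutes with $\mathcal F_2$, and it clearly commutes with $\tau_2$. Apply 1.4(a) in each tensor factor. The signs $(-1)^{d'}$ and $(-1)^{d''}$ cancel. Hence conjugation by $\mathcal F_2$ takes $\sum g_{ab}\Psi_{ab,j}\tau_2$ to $\sum(\Phi g\Phi)_{ab}\Psi_{ab,j}\tau_2$, for any matrix $g$. Since
$$\Phi\,\tau^y\sigma^x\,\Phi=\sigma^y\tau^x=(-1)^{xy}\tau^x\sigma^y,$$
(a) follows.

From the definitions we also have
$$\sigma_2\gamma^{xy}_j=(-1)^y\gamma^{xy}_j\sigma_2,\qquad \tau_2\gamma_j^{xy}=(-1)^x\gamma_j^{xy}\tau_2 .\tag b$$

**4.3.** Let $(u,s,h)$ be a triple. Decompose $\mathbf C^N$ into joint eigenspaces of $(s,h)$, and each of these into Jordan blocks of $u$. Call a block *marked* if its size is odd and both $s$ and $h$ act on it by $\pm1$. The unmarked blocks come in pairs of equal size. Let $\nu$ be the partition with one part for each such pair.

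Number the marked blocks $1,\dots,M$ so that their sizes $2j_i+1$ are weakly decreasing. Let $s$ and $h$ act on block $i$ by $(-1)^{x_i}$ and $(-1)^{y_i}$. Since $\det s=\det h=1$,

(a) *$\sum x_i$ and $\sum y_i$ are even.*

Interchanging $s$ and $h$ preserves $\nu$ and the $j_i$, and interchanges $x_i$ and $y_i$. Put
$$P(u,s,h)=\sum_{\phi\in\operatorname{Irr}\tilde A(u,s)}\phi(h)\,P(u,s,\phi).$$

(b) *We have*
$$P(u,s,h)=(-1)^{\sum_{l<i}(1+x_l+x_i)y_i}\;\mathsf h_\nu[Y]\;\gamma^{x_1y_1}_{j_1}\cdots\gamma^{x_My_M}_{j_M}(1\otimes1).$$

Consider one of the elements $u^\pm$ of 3.4, and number its blocks separately for the moment. Use the order of decreasing size, preserving the given order of the marked blocks and keeping the two blocks of an unmarked pair adjacent. Put $y_i=0$ on the unmarked blocks. On such a pair, $h$ has mutually inverse eigenvalues.

The value of $\phi^\pm$ on $h$ is the product of the $\phi^\pm(k_i)$ with $y_i=1$. By 2.1 this equals $\prod_i((-1)^{i-1}\epsilon_i)^{y_i}$. By 2.6(a), the product $\psi_{\epsilon_1,j_1}\psi_{\epsilon_2,j_2}\cdots$ vanishes unless $(\epsilon_i)$ is admissible. Therefore 2.3(a) gives
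$$\sum_{\phi^\pm}\phi^\pm(h)H(u^\pm,\phi^\pm)=(-1)^{\sum_i(i-1)y_i}\prod_i\bigl(\psi_{+,j_i}+(-1)^{y_i}\psi_{-,j_i}\bigr)\,1 ,$$
with the factors in increasing order of $i$.

By 2.6(a), an unmarked pair contributes $(\psi_{+,j}+\psi_{-,j})^2=\mathsf h_{2j+1}[X_++X_-]$, which can be moved to the left. Removing the pair does not change the sign. After applying $\rho$, these factors and $\mathsf h_\mu[Y]$ together give $\mathsf h_\nu[Y]$.

The operators for $u^+$ and for $u^-$ act on different tensor factors. So we may interleave them in the order of the marked blocks, and then apply 4.1(a). In this numbering, the sign has exponent $\sum_i y_i\,\#\{l<i;\ x_l=x_i\}$. This proves (b).

**4.4.** We now prove:

(a) *$\mathcal F_2P(u,s,h)=P(u,h,s)$, and $P(u,s,h)$ is fixed by $\sigma_2$ and $\tau_2$.*

The vector $1\otimes1$ is fixed by $\mathcal F_2,\sigma_2,\tau_2$. The second assertion therefore follows from 4.2(b) and 4.3(a),(b).

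Using 4.2(b) to insert a factor $\tau_2$ after each $\gamma$, we can rewrite 4.3(b) as
$$P(u,s,h)=(-1)^{e(x,y)}\,\mathsf h_\nu[Y]\,(\gamma^{x_1y_1}_{j_1}\tau_2)\cdots(\gamma^{x_My_M}_{j_M}\tau_2)(1\otimes1),$$
$$e(x,y)=\sum_{l<i}(x_i+y_i+x_iy_i+x_ly_i).$$
By 1.5(a), $\mathcal F_2$ commutes with $\mathsf h_\nu[Y]$. By 4.2(a) it follows that $\mathcal F_2P(u,s,h)=(-1)^{E}P(u,h,s)$, where
$$E=e(x,y)+e(y,x)+\sum_ix_iy_i\equiv\sum_{l\ne i}x_ly_i+\sum_i x_iy_i=\Bigl(\sum_l x_l\Bigr)\Bigl(\sum_i y_i\Bigr)\pmod2 .$$
By 4.3(a), $E$ is even. This proves (a).

**4.5. Proof of the Theorem.** Put $Q(u,s,h)=D_2P(u,s,h)$. By 1.3(a) and 4.4(a), we have in both cases
$$\mathcal F_2Q(u,s,h)=Q(u,h,s),$$
and $Q(u,s,h)$ is fixed by $\sigma_2$ and $\tau_2$.

In case (D), 3.4(a) gives $\operatorname{res}\Pi(u,s,h)=Q(u,s,h)$, and $\mathrm{FT}=\mathcal F_2$. The Theorem follows.

In case (C), each character of $A(u,s)$ has two extensions to $\tilde A(u,s)$, and these agree on $h$. Hence
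$$\operatorname{res}\Pi(u,s,h)=\tfrac12(pr\otimes pr)\,Q(u,s,h).$$
Let $Q_1$ be the component of $Q(u,s,h)$ with $d'\equiv d''\equiv1\pmod4$. Invariance under $\tau_2$ and $\sigma_2$ gives $Q(u,s,h)=Q_1+\sigma_2Q_1$. Therefore $\operatorname{res}\Pi(u,s,h)=(pr\otimes pr)Q_1$. Applying 1.2(a) in both factors, we get
$$2\,\mathrm{FT}\,\operatorname{res}\Pi(u,s,h)=(pr\otimes pr)\,\mathcal F_2Q(u,s,h)=2\operatorname{res}\Pi(u,h,s).$$
The Theorem is proved. ∎

**4.6.** For example, let $G=Sp_4(F)$ and let $u$ have Jordan type $(3,1,1)$. Let $s$ and $h$ act on the three blocks by $(1,-1,-1)$ and $(-1,-1,1)$. Label the principal series characters of $Sp_4(q)$ by bipartitions, and let $\theta$ be the cuspidal unipotent character. By 3.4(a), the restrictions of $\Pi(u,s,h)$ and $\Pi(u,h,s)$ to $K_{2,0}$ are
$$(\emptyset,1^2)+(\emptyset,2)-(1,1)\qquad\text{and}\qquad(\emptyset,1^2)-(1^2,\emptyset)-\theta .$$
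These are interchanged by the Fourier transform of $Sp_4(q)$.

**4.7.** In case (D), suppose that there is at least one marked block. This holds for every elliptic triple, that is, every triple with finite centralizer in a reductive centralizer of $u$. Then $\phi\ne\phi\cdot\det$ for all $\phi$. The restriction of $\Pi(u,s,h)$ to the groups $SO(V)$ is therefore twice the analogous combination for these groups, and the same holds for $\Pi(u,h,s)$. So the Theorem also gives the identity for $SO(V)$, with the transform induced by $\mathcal F_2$ on the groups $S(O\times O)$.

## 5. Almost characters

**5.1.** In this section $G=Sp_{2n}(F)$. Let $P_J$ run over the standard parahoric subgroups, where $J$ is a proper subset of the set of $n+1$ simple affine reflections. Let $\operatorname{res}_J$ be parahoric restriction. Let $\mathrm{FT}_J$ be the Fourier transform of the reductive quotient; it is the identity on factors of type $A$.

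Harish-Chandra restriction from $Sp_{2m}(q)$ to the groups $GL_l(q)\times Sp_{2m-2l}(q)$ is the substitution $X_\pm\mapsto X_\pm+X_0$, with $X_0$ a new alphabet. By 1.5(a) and 1.2(a) it commutes with the Fourier transform. Hence:

(a) *For every $J$ and every triple, $\mathrm{FT}_J\operatorname{res}_J\Pi(u,s,h)=\operatorname{res}_J\Pi(u,h,s)$.*

**5.2.** Let $g\in G$ be regular elliptic. By [SS, III.4] (see [MS] for arbitrary $F$), the character of a unipotent representation $\pi$ of finite length is given by the finite sum
$$\operatorname{ch}_\pi(g)=\sum_J(-1)^{n-|J|}\sum_{xP_J\in(G/P_J)^g}(\operatorname{res}_J\pi)(x^{-1}gx).$$
Define the *almost character* $t_\pi(g)$ by the same formula, with $\operatorname{res}_J\pi$ replaced by $\mathrm{FT}_J\operatorname{res}_J\pi$.

By [Sh1], [W1], the Fourier transform of a unipotent character is, up to a scalar, the characteristic function of a character sheaf. So $t_\pi(g)$ counts rational points of affine Springer fibres, with weights given by character sheaves.

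Inverting the definition of $\Pi(u,s,h)$ and using 5.1(a), we obtain:

(a) *Let $h$ run over representatives of finite order for the elements of $A(u,s)$. On the regular elliptic set,*
$$t_{\pi(u,s,\phi)}=\frac1{|A(u,s)|}\sum_h\ \sum_{\phi'\in\operatorname{Irr}A(u,h)}\phi(h)\,\phi'(s)\,\operatorname{ch}_{\pi(u,h,\phi')} .$$

Thus the almost characters attached to $u$ span the same space as the irreducible tempered characters attached to $u$. The transition coefficients are those of the nonabelian Fourier transform of the centralizer of $u$.
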